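# Finite presentations for Torelli groups of right-angled Artin groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Day proved that the group $\mathrm{IAut}\,A_\Gamma$ of automorphisms of a right-angled Artin group acting trivially on homology is finitely generated. We determine exactly when it is finitely presented. The answer is a condition on the domination order of $\Gamma$, and when the condition fails the second rational homology is infinite dimensional. We also prove that the Torelli subgroup of the Fouxe-Rabinovitch group of $A_1*\cdots*A_k*F_m$ is finitely presented for $m\ge4$, whenever the $A_i$ are finitely presented with finitely generated centers.

## 1. Introduction

### 1.1. Background

Let $A_\Gamma$ be the right-angled Artin group of a finite simplicial graph $\Gamma$. Its *Torelli group* $\mathrm{IAut}\,A_\Gamma$ is the kernel of $\mathrm{Aut}\,A_\Gamma\to\mathrm{Aut}\,H_1(A_\Gamma)$. Day [Da] extended a theorem of Magnus by showing that this group is finitely generated, and proposed the study of its homological properties. Wade [Wa] computed its abelianization. Toinet [To] showed that the subgroup generated by partial conjugations is finitely presented.

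For $IA_n=\mathrm{IAut}\,F_n$, Krstić and McCool [KM] showed that $IA_3$ is not finitely presented, and Bestvina, Bux and Margalit [BBM1] found the obstruction in $H_2$. Day and Putman [DP] gave a presentation of $IA_n$ that is finite up to the action of $\mathrm{Aut}\,F_n$. Ershov [Er] proved finite presentability for some groups between $IA_n$ and $\mathrm{Aut}\,F_n$, and discusses the long-standing question for $IA_n$ itself. For surfaces, Gaifullin [Ga] proved that the homology of the Torelli group is finitely generated in a stable range.

Here we settle the question of finite presentability for every graph.

### 1.2. Thick triples

Write $v\le x$, and say that $x$ *dominates* $v$, if $\mathrm{lk}(v)\subset\mathrm{st}(x)$. The *class* of $v$ is the set of $u$ with $u\le v\le u$.

**Definition 1.1.** A *triple* $(v;x,y)$ consists of three distinct vertices such that $x$ and $y$ dominate $v$ and are not adjacent. It determines the *commutator transvection* $v\mapsto v[x,y]$. The triple is *thick* if there is a vertex $w$, whose class has at least four elements, with
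$$v\le w,\qquad w\le x,\qquad w\le y.$$

**Example 1.2.** A complete graph has no triples. The edgeless graph on $n$ vertices has triples when $n\ge3$, and they are thick when $n\ge4$.

**Example 1.3.** For $\mathbb Z^2*F_m$, all triples are thick exactly when $m\ne2,3$. For $\mathbb Z^2*\mathbb Z^2*F_m$, all triples are thick exactly when $m\neq1,2,3$.

**Example 1.4.** For $\langle v\rangle*(F_r\times\mathbb Z)$ with $r\ge2$, all triples are thick exactly when $r\ge4$. Here the class of $v$ is a single vertex, so $w$ must be taken strictly above $v$.

### 1.3. Statement of results

**Theorem A.** *For a finite graph $\Gamma$ the following are equivalent:*

1. *$\mathrm{IAut}\,A_\Gamma$ is finitely presented;*
2. *$H_2(\mathrm{IAut}\,A_\Gamma;\mathbb Q)$ is finite dimensional;*
3. *every triple in $\Gamma$ is thick.*

Day expected that these groups would generally lack classifying spaces of finite type. Corollary 5.3 shows that such a space exists only when $\Gamma$ has no triples.

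For a free product $\Pi=A_1*\cdots*A_k*F_m$, the Fouxe-Rabinovitch group $\mathrm{FR}(\Pi)$ consists of the outer automorphisms that act on each $A_i$ as a conjugation. Let $T(\Pi)$ be the subgroup acting trivially on $H_1(\Pi)$.

**Theorem B.** *Let $k\ge0$, and let $A_1,\dots,A_k$ be nontrivial finitely presented groups with finitely generated centers. If $m\ge4$, then $T(\Pi)$ is finitely presented.*

The case $k=0$ covers $IA_n$ for $n\ge 4$, so we do not assume that case. Theorem A is not a formal consequence of Theorem B. The normal series we use has factors that are not finitely presented, even when every triple is thick, as happens in Example 1.4. Their relations reduce to finitely many only under the action of automorphisms supported higher in the domination order.

The plan of treating one transvection at a time and then applying bounded generation is Gaifullin's [Ga]. For presentations, the arithmetic group acts only on a germ, so bounded generation does not apply directly. Section 3 overcomes this by lifting the Mennicke symbol argument of Carter and Keller [CK] to a central extension. The use of nonstandard integers follows Carter, Keller and Paige (see [Mo]). Section 4.1 uses the symmetry of $\Sigma$-invariants as in [EH, CEP]. The complexes in Section 4.2 are modeled on those of [BBM2, HaM].

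## 2. Background

**Right-angled Artin groups.** Let $\mathrm{Out}^0A_\Gamma$ be the subgroup of $\mathrm{Out}\,A_\Gamma$ generated by inversions, transvections and partial conjugations. A partial conjugation by $x$ may act on any union of components of $\Gamma-\mathrm{st}(x)$. Let $\mathrm{IOut}\,A_\Gamma$ be the image of $\mathrm{IAut}\,A_\Gamma$ in $\mathrm{Out}\,A_\Gamma$. An outer automorphism is *trivial on* a vertex set $\Delta$ if some representative fixes $\Delta$ pointwise.

* **(A1)** $\mathrm{IAut}\,A_\Gamma$ is generated by the partial conjugations and commutator transvections [Da, §3].
* **(A2)** Call $\Delta$ *invariant* if it is upward closed and meets at most one component of $\Gamma-\mathrm{st}(x)$ for each $x\notin\Delta$. Restriction then defines a homomorphism $\mathrm{Out}^0A_\Gamma\to\mathrm{Out}\,A_\Delta$. The set $\Gamma_{\ge v}$ of vertices dominating $v$ is invariant [DW, §§2–3].
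* **(A3)** The subgroup of $\mathrm{Out}^0A_\Gamma$ that is trivial on each member of a family of vertex sets is generated by the inversions, transvections and partial conjugations it contains. Its level 3 congruence subgroup has a finite classifying space. In particular it is finitely presented [DW, Theorem D and the relative form of Theorem B].

**Free products.** Let the $A_i$ be as in Theorem B. A *splitting* of $\Pi$ is a minimal action on a simplicial tree, without inversions, with trivial edge stabilizers and with every $A_i$ elliptic. We suppress vertices of valence two with trivial stabilizer. Each vertex group is a free product of conjugates of some $A_i$ with a free group. The ranks of these free groups and the rank of the quotient graph sum to $m$. A splitting is *Grushko* if its nontrivial vertex stabilizers are the conjugates of the $A_i$. We use the following standard facts [Gi, GL1, GL2, HM, Le].

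* **(P1)** $\mathrm{FR}(\Pi)$ is finitely presented. It is generated by inversions and transvections of the free generators, together with conjugations of single factors.
* **(P2)** A splitting is determined by its one-edge collapses. The Grushko splittings form a contractible poset under collapse. Those refining a given splitting form a nonempty connected subposet: one varies the Grushko trees of the vertex groups and slides the attaching points.
* **(P3)** An element of a vertex group and an incident end of an edge determine a *twist*. Twists at different ends commute. The twists generate a normal subgroup of the group of outer automorphisms that preserve the splitting and fix its quotient graph.

The image of $\mathrm{FR}(\Pi)$ in $\mathrm{Aut}\,H_1(\Pi)$ is $V\rtimes\mathrm{GL}(m,\mathbb Z)$, where $V=\mathrm{Hom}(\mathbb Z^m,\bigoplus H_1(A_i))$.

**Lemma 2.1.** *The group $T(\Pi)$ is finitely generated.*

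*Proof.* Choose surjections $A_i'\to A_i$, where $A_i'$ is the right-angled Artin group of a cycle of length at least five. Put $\Pi'=A_1'*\cdots*A_k'*F_m$. The generators in (A1) all lie in $\mathrm{FR}(\Pi')$, so $T(\Pi')=\mathrm{IOut}\,\Pi'$ is finitely generated. By (P1), $\mathrm{FR}(\Pi')\to\mathrm{FR}(\Pi)$ is onto. The quotient of $T(\Pi)$ by the image of $T(\Pi')$ is therefore a quotient of the finitely generated abelian group $\ker(V'\to V)$. ∎

**$\Sigma$-invariants.** Let $M$ be finitely presented. The invariants $\Sigma^1(M)$ and $\Sigma^2(M)$ are open subsets of the sphere of nonzero characters $M\to\mathbb R$, taken up to positive scaling.

* **(S1)** A normal subgroup with abelian quotient is finitely generated (respectively, finitely presented) if and only if every nonzero character vanishing on it lies in $\Sigma^1(M)$ (respectively, $\Sigma^2(M)$) [BNS, Re].
* **(S2)** Suppose $M$ is the fundamental group of a finite graph of finitely presented groups. A character that lies in $\Sigma^2$ of each vertex group and in $\Sigma^1$ of each edge group lies in $\Sigma^2(M)$ [Me].

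**The group $\mathrm{SL}(m,\mathbb Z)$.** Write $e_{ij}(a)$ for the elementary matrices.

* **(L1)** For $m\ge3$, every element is a product of a bounded number of elementary matrices [CK].
* **(L2)** For $m\ge3$, word length is comparable to the logarithm of the matrix norm [LMR].
* **(L3)** Fix a finite presentation, with $m\ge4$. A null word of length $n$ is freely equal to a product of conjugates of relators by words of length $O(n)$. Indeed the Dehn function is quadratic [Yo, LY], which implies a linear isodiametric inequality [Pa].
* **(L4)** For $m\ge4$ and any commutative ring $R$, the kernel of the map from the Steinberg group $\mathrm{St}(m,R)$ to $\mathrm{SL}(m,R)$ is central [vdK].

We also use Linnik's theorem: each invertible residue class modulo $q$ contains a prime bounded by a fixed polynomial in $q$.

## 3. A criterion for finite presentability

**Definition 3.1.** A group $P$ with a surjection $\nu\colon P\to\mathbb Z$ is *tame* if every homomorphism from a finitely presented group to $P$ factors through a homomorphism $\widetilde P\to P$ for which $\widetilde P\to\mathbb Z$ is onto with finitely presented kernel.

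Throughout this section $m\ge4$ and $Q=V\rtimes\mathrm{SL}(m,\mathbb Z)$, with $V$ a finitely generated abelian group. The *letters* are the $e_{ij}(\pm1)$ and the members of a finite symmetric generating set of $V$. Our goal is the following theorem.

**Theorem 3.2.** *Let $1\to N\to G\to Q\to1$ be exact, with $G$ finitely presented and $N$ finitely generated. If the preimage of $\langle s\rangle$ is tame for every letter $s$ of infinite order, then $N$ is finitely presented.*

### 3.1. Germ actions

A *germ action* of $Q$ consists of sets $\mathcal X=\mathcal X_0\supset\mathcal X_1\supset\cdots$ and a map $s\colon\mathcal X\to\mathcal X$ for each letter, subject to two conditions:

* for each $s$ and $n$ there is $n'$ with $s\mathcal X_{n'}\subset\mathcal X_n$;
* each word representing $1\in Q$ acts as the identity on some $\mathcal X_n$.

A set of words is *stable* if for every $n$ there is $n'$ such that all words in the set map $\mathcal X_{n'}$ into $\mathcal X_n$.

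**Proposition 3.3.** *If $\{s^j: j\ge0\}$ is stable for every letter $s$, then the set of all words is stable.*

We work in ultrapowers over a nonprincipal ultrafilter on $\mathbb N$, and put $R={}^*\mathbb Z$. An object is *internal* if it is an ultraproduct of ordinary objects. Induction over $R$ is valid for internal statements. The word *finite* keeps its ordinary meaning.

Let $\mathcal D=\bigcap_{n\in\mathbb N}{}^*\mathcal X_n$. It suffices to show that every internal word maps $\mathcal D$ into $\mathcal D$, since a sequence of counterexamples to stability defines an internal word that does not. Evaluating at a point and using induction gives the following principle.

> $(*)$ If $(w_c)$ is an internal family of words indexed by an interval in $R$, and consecutive members agree on $\mathcal D$, then all members agree on $\mathcal D$.

Finite null words act trivially on $\mathcal D$. By hypothesis, $s^a$ preserves $\mathcal D$ for each letter $s$ and each $a\in R$. Applying $(*)$ to one exponent at a time shows that $s^as^b=s^{a+b}$ on $\mathcal D$, and that powers of commuting letters commute. In the same way, the maps $x_{ij}(a)=e_{ij}(1)^a$ satisfy the Steinberg relations on $\mathcal D$.

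Likewise, an internal word agrees on $\mathcal D$ with a product $vw$, where $v$ is a finite product of powers of letters from $V$ and $w$ is an internal word in the $e_{ij}(\pm1)$. To see this, put longer and longer suffixes in this form and apply $(*)$. So we may assume that $V=0$.

Replace $\mathcal X_n$ by $\mathcal X_n\times\mathrm{SL}(m,\mathbb Z)$, with the letters acting on the second factor by multiplication. Fix $p\in\mathcal D$. Let $O$ be its orbit under $\mathrm{St}(m,R)$, and let $E$ be the resulting group of permutations of $O$. By (L1) and (L4), the second factor gives a central extension
$$E\longrightarrow\mathrm{SL}(m,R).$$
An element fixing a point of $O$ lies in the kernel, hence is central, hence fixes all of $O$. Thus $E$ acts freely.

Write $|u|$ for the length of $u\in E$ in the generators $x_{ij}(a)$. A family in $E$ is *internal* if it is given by an internal family of products of at most $L$ generators, for some finite $L$. Equality in $E$ can be tested at $p$, so identities between internal families can be proved by induction.

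We use *bounded* to mean bounded in terms of $m$ alone. By (L1), internal families of matrices lift to internal families in $E$. Also each element of $E$ is a central element times an element of bounded length. Hence conjugation changes length by a bounded amount.

### 3.2. Bounded generation in the central extension

For $g,g'\in\mathrm{SL}(2,R)$, let $g\oplus g'$ be the block diagonal matrix in the first four coordinates. For a $2\times2$ matrix $h$, let $x^+(h)$ and $x^-(h)$ be the products of four generators lifting
$\left(\begin{smallmatrix}1&h\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\h&1\end{smallmatrix}\right)$.

**Sublemma 3.4.** *Conjugation by a lift of $g\oplus g'$ sends $x^+(h)$ to $x^+(ghg'^{-1})$ and $x^-(h)$ to $x^-(g'hg^{-1})$. Lifts of $g\oplus1$ commute with lifts of $1\oplus g'$.*

*Proof.* By (L1), $g\oplus1$ is a finite product of elementary matrices with indices in $\{1,2,4\}$. So its lifts normalize the subgroup generated by $x_{31},x_{32},x_{34}$ and the subgroup generated by $x_{13},x_{23},x_{43}$. Both subgroups inject into $\mathrm{SL}(m,R)$, so the action can be read off from matrices. Exchanging $3$ and $4$, and then exchanging the blocks, gives the first assertion.

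In particular, a lift of $g\oplus1$ commutes with $x_{34}(\pm1)$ and $x_{43}(\pm1)$. Write $1\oplus g'$ as an internal word in the corresponding letters, lift its prefixes to an internal family, and use induction. ∎

For positive $r\in R$, let $R'$ be the ring of all $a\in R$ with $|a|\le2^{Lr}$ for some finite $L$.

**Lemma 3.5.** *There is $M=M(m)$ with the following property. Suppose $\sigma\colon\mathrm{SL}(m,R')\to E$ is a homomorphic section with $\sigma(e_{ij}(a))=x_{ij}(a)$. Suppose that, for each finite $L$, its restriction to matrices with entries of size at most $2^{Lr}$ is internal. Then $|\sigma(g)|\le M$ for all $g$.*

*Proof.* **Step 1: reduction to a special matrix.** A bounded number of elementary operations reduces $g$ to $\alpha\oplus1$, with $\alpha=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$. The coefficients come from the Chinese remainder theorem and Bézout's identity, so they have polynomial size and lie in $R'$.

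If $a=0$ we are done. Otherwise Linnik's theorem lets us make $c$ an odd prime by a row operation over $R'$. It then lets us make $b$ a prime with $bc\equiv-1\pmod{a(c-1)}$ by a column operation over $R'$. Now $b\equiv-1\pmod{c-1}$, so $(b-1)/2$ and $(c-1)/2$ are coprime integers.

**Step 2: lifting conjugation by $\delta=\mathrm{diag}(1,c)$.** Let $G_0<\mathrm{SL}(2,R)$ be defined by $g_{21}\equiv0\pmod c$. Let $G_1\lhd G_0$ be defined by the further condition $g_{22}\equiv1\pmod c$. Write $g^\delta=\delta^{-1}g\delta$. For $g\in G_1$, the matrix $h=\delta^{-1}(g-1)$ has entries in $R$. For a lift $u$ of $g\oplus1$, put
$$\Theta(u)=x^-(-h)\,x^+(-\delta)\,u\,x^-(h)\,x^+(\delta).$$
This is a lift of $1\oplus g^\delta$, by Vaserstein's identity relating $g=1+\delta h$ to $g^\delta=1+h\delta$.

The matrix associated with a product $gg'$ is $hg'+h'=h+g^\delta h'$. By Sublemma 3.4 and the first expression, $u\mapsto ux^-(h)$ is a homomorphism. Hence so is its conjugate $u\mapsto x^-(h)\Theta(u)$. By the second expression, $\Theta$ is a homomorphism.

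For $k\in G_0$ with entries in $R'$, set
$$\Theta(\sigma(k\oplus1))=\sigma(1\oplus k^\delta).$$
If $k\in G_1$, this agrees with the first definition, because $\sigma$ is a homomorphism. Conjugation by $\sigma(k\oplus k^\delta)$ fixes $x^+(\delta)$. It replaces $h$ by $k^\delta hk^{-1}$, which is the matrix associated with $kgk^{-1}$. Since lifts of the two blocks commute, the two definitions are compatible with conjugation.

Every coset of $G_1$ in $G_0$ has a representative with entries of size at most $|c|$. So $\Theta$ extends to a homomorphism on the whole preimage of $G_0\oplus1$. It covers $g\oplus1\mapsto1\oplus g^\delta$, fixes the central kernel, and takes internal families to internal families.

For $g\in G_1$, Sublemma 3.4 gives $|\Theta(u)u^{-1}|\le16$. Since $-1$ is a bounded product of elementary matrices over $\mathbb Z$, it follows that
$$|\Theta(u)u^{-1}|\text{ is bounded whenever }g\in\pm G_1.\tag{3.1}$$

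**Step 3: comparing the two primes.** For $j\in R$, let $u_j$ be an internal family of lifts of $\alpha^j\oplus1$. Put $\Delta(j)=\Theta(u_j)u_j^{-1}$, which does not depend on the lift. By (3.1) and Fermat's theorem, $|\Delta(j)|$ is bounded when $(c-1)/2$ divides $j$.

Let $\Theta'$ be the homomorphism of Step 2 with $-b$ in place of $c$, and let $\delta'=\mathrm{diag}(1,-b)$. Put $\omega=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ and $e=e_{12}(d-a)$. Then
$$\alpha^\delta=\begin{pmatrix}a&bc\\1&d\end{pmatrix},\qquad(\omega\alpha\omega^{-1})^{\delta'}=\begin{pmatrix}d&bc\\1&a\end{pmatrix}=e\,\alpha^\delta e^{-1}.$$
With $\hat\omega=\sigma(\omega\oplus1)$ and $\hat e=\sigma(1\oplus e)$, we claim that
$$\Theta(u_j)=\hat e^{-1}\,\Theta'(\hat\omega u_j\hat\omega^{-1})\,\hat e .$$
Both sides are homomorphisms in $u_j$ that fix the central kernel, and they agree on $\sigma(\alpha\oplus1)$. The claim follows by induction on $j$. Since $\hat\omega$ and $\hat e$ have bounded length, (3.1) for $\Theta'$ shows that $|\Delta(j)|$ is also bounded when $(b-1)/2$ divides $j$.

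Write $1=i+j$ with $i$ divisible by $(c-1)/2$ and $j$ divisible by $(b-1)/2$. Then $\Delta(1)=\Delta(i)\,u_i\Delta(j)u_i^{-1}$ has bounded length. Finally,
$$\Delta(1)=\sigma(1\oplus\alpha^\delta)\,\sigma(\alpha\oplus1)^{-1}\quad\text{and}\quad\alpha^\delta=e_{12}(a-1)e_{21}(1)e_{12}(d-1).$$
So $|\sigma(\alpha\oplus1)|$ is bounded. ∎

*Proof of Proposition 3.3.* Take $M\ge1$ as in Lemma 3.5. We show that every internal word sends $p$ into the internal set $O_M=\{up:|u|\le M\}\subset\mathcal D$. If not, let $r\ge2$ be the least length of a word that fails.

Let $w=s_l\cdots s_1$ with $l<r$. There is an internal family $u_i$ with $|u_i|\le M$ and $s_i\cdots s_1p=u_ip$. Freeness gives $u_{i+1}=s_{i+1}u_i$. By induction, $w$ acts as $u_l$ at every point of $O$. Consequently every word of length at most $Lr$, with $L$ finite, acts on $O$ as an element of $E$ of length at most $2LM$. Call these words *short*.

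A short null word $w$ acts trivially on $O$. Indeed, by (L3) it is freely equal to an internal product of short conjugates of relators. Choose a finite $n$ so that the relators and the cancelling pairs act trivially on $\mathcal X_n$. Applied to $p$, a short word passes only through points of $O\subset{}^*\mathcal X_n$. Hence each of the conjugates fixes $p$, and so does their product. Free reduction of this product, or of $w$, does not change the image of $p$. So $wp=p$.

By (L2), the values of short words are exactly the elements of $\mathrm{SL}(m,R')$. We obtain a homomorphic section $\sigma$ that is internal as required in Lemma 3.5. Induction on $a$ gives $\sigma(e_{ij}(a))=x_{ij}(a)$. By the lemma, every short word sends $p$ into $O_M$. This contradicts the choice of $r$. ∎

### 3.3. The germ of relations

*Proof of Theorem 3.2.* Write $N=F/J$ with $F$ free of finite rank. Let $J_n$ be the normal closure of the elements of $J$ of length at most $n$. Let $\mathcal X_n$ be the set of normal subgroups $I\lhd F$ with $J_n\subset I\subset J$.

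For each letter $s$, choose a lift $\tilde s\in G$ and an endomorphism $\theta_s$ of $F$ inducing $x\mapsto\tilde s^{-1}x\tilde s$ on $N$. Put $sI=\theta_s^{-1}(I)$. This is a germ action. The first condition holds because $J_n$ is finitely normally generated. The second holds because the endomorphism $\theta_w$ attached to a null word $w$ agrees with an inner automorphism modulo some $J_n$.

The powers of a letter of finite order form a stable set. Let $s$ have infinite order, and fix $n$. The finitely presented group
$$\langle F,t\mid J_n,\ t^{-1}xt=\theta_s(x)\ \ (x\in F)\rangle$$
maps to the preimage of $\langle s\rangle$. Factor this map through a group $\widetilde P$ with finitely presented kernel $\widetilde N$. The map $F\to\widetilde N$ kills $\theta_s^j(J_n)$ for all $j\ge0$. For large $n'$, the map $\widetilde N\to N$ lifts to $F/J_{n'}$, compatibly with the maps from $F$. So $\theta_s^j(J_n)\subset J_{n'}$ for all $j\ge0$, and the powers of $s$ form a stable set.

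Let $I$ be the normal closure of $\bigcup_w\theta_w(J_n)$, where $w$ runs over all words. By Proposition 3.3, $I\subset J_{n'}$ for some $n'$. It remains to show that $I=J$ when $n$ is large.

The group $G$ is finitely presented, so for large $n$ the $\theta_s$ and the inner automorphisms define an action of $G$ on $F/I$. The 1-2-3 theorem [BBMS] says that $G\times_QG\cong N\rtimes G$ is finitely presented, because $N$ is finitely generated, $G$ is finitely presented and $Q$ has type $F_3$. Thus $(F/I)\rtimes G\to N\rtimes G$ is an isomorphism for large $n$. Hence $J=I=J_{n'}$. ∎

## 4. Torelli groups of free products

### 4.1. A fiber product with operators

For a group $B$, put
$$K(B)=\{(u,u')\in B\times B:\ [u]=[u']\in H_1(B)\}.$$
If $B$ is finitely generated, so is $K(B)$. It is generated by the diagonal and the elements $([a,b],1)$ for generators $a,b$. Automorphisms of $B$ act diagonally on $K(B)$. We write $F(S)$ for the free group on a set $S$.

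Call $g\in A*F_q$ *basic* if $A*F_q=\langle g\rangle*B_1$, where $B_1$ is the free product of $A$ with a free group. We call $B_1$ a *complement* of $g$.

**Sublemma 4.1.** *Let $A$ be finitely generated and $q\ge2$. Then $A*F_q$ is generated by finitely many basic elements. Each basic element has two complements that together generate $A*F_q$.*

*Proof.* Use a basis $z_1,\dots,z_q$ and the elements $z_1a$, for generators $a$ of $A$. If $\langle z\rangle*B_2$ is a complement of $g$ with $A\subset B_2$, then so is $\langle gz\rangle*B_2$. ∎

**Proposition 4.2.** *Let $B=A*F_r$, with $A$ finitely presented and $r\ge3$. There is a finite set $S$ of automorphisms of $B$, fixing $A$ pointwise and acting trivially on $H_1(B)$, such that $K(B)\rtimes F(S)$ is finitely presented.*

*Proof.* For any finite set $S$ of such automorphisms, put $M_S=(B\times B)\rtimes F(S)$. A nonzero character $\chi$ of $B$ defines a character $\hat\chi$ of $M_S$ that kills $S$ and sends $(u,u')$ to $\chi(u)-\chi(u')$. These are exactly the nonzero characters vanishing on $K(B)\rtimes F(S)$.

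Let $\Omega_S$ be the open set of $\chi$ with $\hat\chi\in\Sigma^2(M_S)$. Enlarging $S$ replaces $M_S$ by an iterated HNN extension over $B\times B$. By (S1), $\hat\chi$ lies in $\Sigma^1(B\times B)$. So $\Omega_S$ grows with $S$, by (S2). By compactness and (S1), it is enough to show that $\Omega=\bigcup_S\Omega_S$ is the whole character sphere.

Write $B=\langle z\rangle*B_0$ with $B_0=A*F_{r-1}$. Let $\zeta$ send $z$ to $1$ and kill $B_0$. The open set $\Omega$ is invariant under automorphisms of $B$ fixing $A$. Such an automorphism makes any given $\chi$ nonzero on a free generator $z'$ of $B_0$. Powers of $z\mapsto zz'$ then move $\chi$ arbitrarily close to $\zeta$ in the sphere. So it suffices to prove $\zeta\in\Omega$.

The kernel of $\hat\zeta$ on $B\times B$ is $(\ker\zeta\times\ker\zeta)\rtimes\langle d\rangle$, where $d=(z,z)$. It is generated by $B_0\times1$, $1\times B_0$ and $d$. Its relations are those of the two copies of $B_0$, together with
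$$[\,d^{-n}(g,1)d^n,\ (1,h)\,]=1\qquad(n\in\mathbb Z,\ g,h\in B_0).\tag{4.1}$$
So the kernel of $\hat\zeta$ on $M_S$ has a presentation with finitely many generators, the relations (4.1), and finitely many other relations.

Let $g\in B_0$ be basic, with complement $B_1$. Let $\lambda$ send $g$ to $z^{-1}gz$ and fix $z$ and $B_1$. If $\lambda\in S$, then $\lambda$ commutes with $d$ and with $1\times B_1$, and it conjugates $(g,1)$ to $d^{-1}(g,1)d$. These are finitely many relations. Conjugating by powers of $\lambda$, we deduce (4.1) for this $g$, all $h\in B_1$ and all $n$ from the case $n=0$.

By Sublemma 4.1, finitely many such $\lambda$ account for all of (4.1). If $S$ contains them, then $\ker\hat\zeta$ is finitely presented. So $\zeta\in\Omega_S$ by (S1). ∎

### 4.2. The complex of homologous splittings

Let $\Pi$ be as in Theorem B, and let $\xi\colon\Pi\to\mathbb Z$ be a surjection killing every $A_i$. Let $\mathcal Y$ be the simplicial complex whose simplices are the splittings that have a circle as quotient graph and have all vertex groups in $\ker\xi$. Faces are given by collapses.

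**Proposition 4.3.** *If $m\ge4$, then $\mathcal Y$ is connected and simply connected.*

We first enlarge $\mathcal Y$. If $\xi$ kills the vertex groups of a splitting $T$, it defines a cohomology class on the quotient graph. Let $C(T)$ be the affine space of real cochains representing that class. Glue these spaces by identifying a cochain with its restriction to the splitting obtained by collapsing its zero edges.

The signs of the coordinates divide the result into convex cells. Each cell is an oriented splitting together with its nonnegative cochains. The *weight* $W(c)=\sum_e|c(e)|$ is affine and proper on every cell. Let $\mathcal Z$ be the subcomplex of bounded cells.

**Lemma 4.4.** *The complex $\mathcal Z$ is connected and simply connected.*

*Proof.* An unbounded cell contains no line, so it deformation retracts to its boundary. Hence $C(T)\cap\mathcal Z$ is contractible. Consider the poset of pairs $(T,\tau)$, where $T$ is Grushko and $\tau$ is a bounded cell of $C(T)$. Its projection to the poset of Grushko splittings has contractible fibers, so it is contractible by (P2). Its projection to the face poset of $\mathcal Z$ has nonempty connected fibers, again by (P2). So that projection is onto on $\pi_0$ and $\pi_1$. ∎

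Call a cell *horizontal* if $W$ is constant on it. This happens exactly when every vertex of its graph has equal indegree and outdegree. The vertices of $\mathcal Z$ are roses with positive integer weights, so horizontal cells have integer weight.

The graph of a horizontal cell is an edge-disjoint union of directed circuits, each of weight at least one. Since $\xi$ is onto, the horizontal cells of weight one are exactly the simplices of $\mathcal Y$. Every other horizontal cell has a vertex of indegree at least two.

The *top* of a cell is the face on which $W$ is largest. For a horizontal cell $\sigma$, the *descending link* $L(\sigma)$ is the subcomplex of the link of $\sigma$ given by the cells $\tau\ne\sigma$ with top $\sigma$.

Build $\mathcal Z$ from $\mathcal Y$ by taking the horizontal cells in order of weight, and then of dimension, adding with each one all cells that have it as top. Each added cell is a cone from the barycenter of $\sigma$ over its faces not containing $\sigma$. So this step cones off a copy of $\partial\sigma*L(\sigma)$. Proposition 4.3 therefore follows from Lemma 4.4 and the next lemma.

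**Lemma 4.5.** *Let $\sigma$ be horizontal of weight at least two. Then $L(\sigma)$ is nonempty and connected. If $\sigma$ is a vertex, then $L(\sigma)$ is simply connected.*

*Proof.* Choose $l\ge2$ edges, in distinct orbits, pointing into one vertex of the tree of $\sigma$. Equivariantly pull them off to a new vertex with trivial stabilizer, and join this vertex to the old one by an edge pointing toward the old one. Giving the new edge weight $\epsilon$ changes $W$ by $(1-l)\epsilon$. So we obtain a vertex of $L(\sigma)$, called an *in-fold*. *Out-folds* are defined symmetrically. Both kinds exist.

A cell $\tau$ of $L(\sigma)$ *admits* a fold if the chosen edges still end at a common vertex in the tree of $\tau$. This property passes to faces. The fold can then be performed in $\tau$, unless it is already present. Its edge separates the graph of new edges, so its weight varies independently of theirs. Hence if $\tau$ admits an in-fold $\phi$ and an out-fold $\psi$, then the join $\tau*\phi*\psi$, with repetitions deleted, is a cell of $L(\sigma)$. Every in-fold admits every out-fold.

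Every cell $\tau$ of $L(\sigma)$ admits an in-fold. Indeed, the difference between interior points of $\tau$ and $\sigma$ is a coboundary that is positive on the new edges. So the new edges contain no directed circuit, and some vertex $s$ is the tail of a new edge and the head of none. Starting in the interior of $\sigma$, add $\epsilon$ to the edges leaving $s$ and subtract $\epsilon$ from those entering $s$. This moves off $\sigma$ within $\tau$, so $W$ decreases. Thus $s$ has at least two incoming edges, all of them old, and these give the in-fold. Symmetrically, $\tau$ admits an out-fold.

It follows that $L(\sigma)$ is connected. Given an edge loop, push each edge across an in-fold that it admits. Then replace each original vertex by an out-fold that it admits. The loop now alternates between in-folds and out-folds. So it suffices to contract the squares $\phi\psi\phi'\psi'$.

Write $\phi\approx\phi'$ if these squares are null-homotopic for all out-folds $\psi,\psi'$. This is an equivalence relation, and we need only consider folds of two edges. A square is null-homotopic whenever one vertex admits all four of its folds.

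Suppose $\sigma$ is a rose with at least three petals. Two in-folds that share exactly one orbit of edges are both admitted by an in-fold of three edges, so they are equivalent. This makes all in-folds equivalent.

Suppose $\sigma$ has two petals. Its vertex group is $B=A*F_{m-2}$, where $A$ is a free product of conjugates of the $A_i$. Let $e_1,e_2$ represent the incoming edges at the vertex fixed by $B$, and let $f_1,f_2$ represent the outgoing ones. The folds are
$$\phi(b)=\{e_1,be_2\},\qquad\psi(c)=\{f_1,cf_2\}\qquad(b,c\in B).$$
Let $g$ be basic with complement $B_1$. Replace the vertex by the Bass–Serre tree of $\langle g\rangle*B_1$. Attach $e_1,be_2$ at the vertex fixed by $g$, and attach $f_1,cf_2$ at the vertex fixed by $B_1$. Orient the new edge from the first of these to the second.

This is a vertex of $L(\sigma)$. It admits $\phi(b)$, $\phi(gb)$, $\psi(c)$ and $\psi(hc)$ for every $h\in B_1$. Since $m-2\ge2$, Sublemma 4.1 applies. The complements of $g$ generate $B$, so $\phi(b)\approx\phi(gb)$. The basic elements generate $B$, so all in-folds are equivalent. ∎

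### 4.3. Finite presentation of $T(\Pi)$

Tameness passes to directed colimits. We need two further closure properties.

**Lemma 4.6.** *Let $\nu\colon P\to\mathbb Z$ be onto.*

1. *Suppose $P$ is tame. Then so is its quotient by any set of elements of $\ker\nu$, each of which commutes with some element of $\nu^{-1}(1)$.*
2. *Suppose $P$ acts on a connected, simply connected simplicial complex, and that each simplex stabilizer fixes its simplex pointwise and maps onto $\mathbb Z$. Suppose the vertex stabilizers are tame. Suppose each edge stabilizer $P_e$ contains some $t_e\in\nu^{-1}(1)$ such that every finite subset of $P_e\cap\ker\nu$ lies in a finitely generated subgroup of $P_e\cap\ker\nu$ normalized by $t_e$. Then $P$ is tame.*

*Proof.* (1) By passing to colimits, it suffices to kill one element $\rho$, commuting with $t\in\nu^{-1}(1)$. A map from a finitely presented group to the quotient is described by finitely many elements of $P$ and finitely many equations among them and $\rho$. Lift these, together with $[\rho,t]=1$, to a group $\widetilde P$ with finitely presented kernel $\widetilde N$. The lift of $\rho$ has the same normal closure in $\widetilde P$ as in $\widetilde N$. Killing it leaves the kernel finitely presented.

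(2) Let $P_1$ be the group of all lifts of elements of $P$ to the universal cover of the $1$-skeleton. It is the fundamental group of a graph of groups with groups $P_v$ and $P_e$. A map from a finitely presented group to $P_1$ involves only a finite connected subgraph, and only finitely many elements and relations of its vertex and edge groups.

For each of these edges, choose a finitely generated subgroup of $P_e\cap\ker\nu$, normalized by $t_e$, which together with $t_e$ generates the elements involved. Let $\widetilde P_e$ have as generators $t_e$ and the generators of this subgroup. Impose only relations expressing the conjugates of those generators by $t_e^{\pm1}$. Then $\widetilde P_e$ is finitely presented, and its kernel over $\mathbb Z$ is finitely generated.

By tameness, choose $\widetilde P_v\to P_v$, with finitely presented kernel over $\mathbb Z$, to which the relevant elements, relations and maps $\widetilde P_e\to P_v$ lift. The given map factors through the fundamental group of the resulting graph of spaces. The infinite cyclic cover of this space is a graph of spaces over the same finite graph. By van Kampen's theorem its fundamental group is finitely presented. So $P_1$ is tame.

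The group $P$ is obtained from $P_1$ by killing the boundary loops of triangles. An element of $\nu^{-1}(1)$ fixing a triangle has a lift that commutes with its boundary loop. So (1) applies. ∎

*Proof of Theorem B.* Let $G<\mathrm{FR}(\Pi)$ be the preimage of $V\rtimes\mathrm{SL}(m,\mathbb Z)$, and let $N=T(\Pi)$. By (P1) and Lemma 2.1, $G$ is finitely presented and $N$ is finitely generated. We may choose every letter to have the form
$$h\mapsto h+\xi(h)y\qquad(h\in H_1(\Pi)),$$
with $\xi$ as in Section 4.2 and $\xi(y)=0$. Suppose $y$ has infinite order, and let $P$ be the preimage of the cyclic group generated by this letter. By Theorem 3.2, it suffices to show that $P$ is tame. We apply Lemma 4.6(2) to its action on $\mathcal Y$.

Consider a simplex with vertex groups $B_1,\dots,B_l$. The kernel of $\xi$ in $H_1(\Pi)$ is $\bigoplus H_1(B_i)$, and $P$ acts trivially on it. Each $B_i$ has nonzero homology or contains a conjugate of some $A_j$. So the stabilizer cannot rotate the circle, and it fixes the simplex pointwise.

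The twists give a homomorphism $\prod(B_i\times B_i)\to G$. With a suitable ordering of the two ends at each vertex, the element $(u_i,u_i')_i$ acts on homology by
$$h\mapsto h+\xi(h)\sum_i([u_i]-[u_i']).$$
So some twist $t$ has $\nu(t)=1$. The twists in $N$ form the image of $\prod K(B_i)$, which is finitely generated. By (P3), any subgroup of the $N$-stabilizer containing this image is normalized by $t$. This verifies the hypotheses on edges and triangles.

A vertex of $\mathcal Y$ is a decomposition $\Pi=B*\langle x\rangle$ with $B=A*F_{m-1}$ and $\xi(x)=1$. Each element of its stabilizer has a unique representative that preserves $B$ and sends $x$ to $xu$ with $u\in B$. So the stabilizer in $P$ is $B_y\rtimes\Lambda$. Here $B_y$ is the preimage of $\mathbb Zy$ in $B$, and $\Lambda<\mathrm{Aut}\,B$ is the preimage of $T(B)$.

Let $S\subset\Lambda$ be a finite set containing the one from Proposition 4.2. The kernel of $\nu$ on $B_y\rtimes(\mathrm{Inn}\,B\rtimes F(S))$ is
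$$[B,B]\rtimes(\mathrm{Inn}\,B\rtimes F(S))\cong K(B)\rtimes F(S).$$
This is finitely presented, since each additional element of $S$ adds finitely many relations. Taking the colimit, $B_y\rtimes(\mathrm{Inn}\,B\rtimes F(\Lambda))$ is tame. The kernel of $\mathrm{Inn}\,B\rtimes F(\Lambda)\to\Lambda$ commutes with $B_y$. So $B_y\rtimes\Lambda$ is tame by Lemma 4.6(1). ∎

## 5. Torelli groups of right-angled Artin groups

Call $v$ *active* if there is a triple $(v;x,y)$. Then $v$ is adjacent to neither $x$ nor $y$. For instance, $x\in\mathrm{lk}(v)$ would give $x\in\mathrm{st}(y)$.

Let $C$ be the class of an active vertex $v$. No $u\in C$ is adjacent to $v$, since that would give $x\in\mathrm{st}(u)=\mathrm{st}(v)$. So $C$ consists of the vertices with the same link as $v$, and all of them are active. Put
$$Z=\Gamma_{\ge v}\cap\mathrm{lk}(v),\qquad D=\Gamma_{\ge v}-(C\cup Z).$$
Let $Y_1,\dots,Y_k$ be the components of $\Gamma-\mathrm{lk}(v)$ that meet $D$, and put $D_i=D\cap Y_i$. Then
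$$A_{\Gamma_{\ge v}}=A_Z\times\Pi_v,\qquad\Pi_v=A_{D_1}*\cdots*A_{D_k}*F(C).$$

**Lemma 5.1.** *Each set $D_i\cup Z$ is invariant.*

*Proof.* A vertex dominating an element of $Z$ lies in $\mathrm{st}(v)$ and is not $v$, so it lies in $Z$. If $d\in D_i$, then $\mathrm{lk}(d)\supsetneq\mathrm{lk}(v)$, so $d$ has a neighbor $u\in Y_i$. A vertex dominating $d$ lies in $\mathrm{st}(u)\subset Y_i\cup\mathrm{lk}(v)$, and hence in $D_i\cup Z$. So the set is upward closed.

For $x\notin\Gamma_{\ge v}$, the condition on components follows from the invariance of $\Gamma_{\ge v}$. For $x\in(C\cup D)-D_i$, we have $Z\subset\mathrm{st}(x)$, and $Y_i$ is a component of $\Gamma-\mathrm{st}(x)$. ∎

### 5.1. The obstruction

Embed $K(F(x,y))$ in $\mathrm{IOut}\,F(v,x,y)$ by letting $(u,u')$ send $v$ to $u^{-1}vu'$. This subgroup is carried by the rank three "toy model" of Bestvina, Bux and Margalit. They prove that its second homology has image of infinite rank in $H_2(\mathrm{IOut}\,F_3)$ [BBM1, §7].

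**Proposition 5.2.** *If some triple is not thick, then $H_2(\mathrm{IAut}\,A_\Gamma;\mathbb Q)$ is infinite dimensional.*

*Proof.* Choose a triple $(v;x,y)$ that is not thick, with $v$ maximal. The class $C$ of $v$ has at most three elements. If it has two or three, change $x$ and $y$ so that $C\subset\{v,x,y\}$.

No vertex $d\ge v$ outside $\{v,x,y\}$ is dominated by two members of this set. If one of the two were in $C$, then $d$ would be in $C$. Otherwise $C=\{v\}$, and $(d;x,y)$ would be a triple that is not thick, contradicting maximality.

Restrict to $\Gamma_{\ge v}$, and then kill every vertex other than $v,x,y$. By the previous paragraph, the generators in (A1) preserve the kernel of this projection. We obtain a homomorphism
$$\mathrm{IAut}\,A_\Gamma\to\mathrm{IOut}\,F(v,x,y).$$
Since $x$ and $y$ dominate $v$, the embedding of $K(F(x,y))$ factors through it. The result quoted above finishes the proof. ∎

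**Corollary 5.3.** *If $\Gamma$ has no triples, then $\mathrm{IAut}\,A_\Gamma$ has a finite classifying space. Otherwise one of its rational homology groups is infinite dimensional.*

*Proof.* Without triples, (A1) shows that $\mathrm{IOut}\,A_\Gamma$ is the subgroup of $\mathrm{Out}^0A_\Gamma$ that is trivial on each single vertex. It has a finite classifying space by (A3). So does $\mathrm{Inn}\,A_\Gamma$, which is a right-angled Artin group.

By Proposition 5.2, the remaining case is that of a thick triple. This provides an active class of size $n\ge4$. Restriction and projection give a map $\mathrm{IAut}\,A_\Gamma\to\mathrm{IOut}\,F_n$ through which $IA_n\to\mathrm{IOut}\,F_n$ factors. By [BBM1], $H_{2n-4}(\mathrm{IOut}\,F_n)$ contains infinitely many independent classes carried by free abelian subgroups that lift to $IA_n$. ∎

### 5.2. Finite presentation of $\mathrm{IAut}\,A_\Gamma$

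From now on every triple is assumed to be thick.

**Lemma 5.4.** *Let $v$ be active. Then $|C|\ge4$ or $|C|=1$. If $|C|=1$, then $k=1$ and $A_D$ is the direct product of its center and groups*
$$A_U=A_{U-C_U}*F(C_U),$$
*where $C_U$ is a class with at least four elements that is dominated by every vertex of $U$.*

*Proof.* If $C$ contains some $v'\ne v$, then there is a triple $(v;v',y)$. Its thickness forces $|C|\ge4$.

Suppose $C=\{v\}$. Let $U$ be a component of the complement graph of $D$ with more than one vertex, and let $x$ be minimal in $U$. Suppose $y\in D-\{x\}$ is not adjacent to $x$. Thickness gives a vertex $w\notin\{x,y\}$, in a class of size at least four, with $v\le w\le x,y$.

Then $(w;x,y)$ is a triple, so $w$ is not adjacent to $x$. It follows that $w\in D$, and then that $w\in U$. By minimality, $w$ lies in the class $C_U$ of $x$. So $|C_U|\ge4$, the vertices of $C_U$ have equal links, and $y\ge x$.

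Each such $y$ is adjacent to all neighbors of $x$. Hence $U=D-\mathrm{lk}(x)$, which gives the stated form of $A_U$. If $D\ne U$, then $D$ is a join and is connected. If $D=U$, then all of $D$ dominates $x$, and Lemma 5.1 applies. In both cases $k=1$. ∎

*Proof of Theorem A.* The implication (1)⇒(2) is clear, and (2)⇒(3) is Proposition 5.2. Assume (3). Since $\mathrm{Inn}\,A_\Gamma$ is finitely presented, it is enough to show that $N=\mathrm{IOut}\,A_\Gamma$ is finitely presented.

Order the active classes so that each comes after those that strictly dominate it. For each class in turn, list the invariant sets
$$D_1\cup Z,\ \dots,\ D_k\cup Z,\ \Gamma_{\ge v}.$$
Call the full list $\Delta_1,\dots,\Delta_q$. Let $N_j$ be the subgroup of $N$ that is trivial on each of $\Delta_1,\dots,\Delta_j$. These subgroups are normal in $N=N_0$, and $N_{j-1}/N_j$ is the image of $N_{j-1}$ in $\mathrm{Out}\,A_{\Delta_j}$.

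By (A1), $N$ preserves the conjugacy class of every inactive vertex. So $N_q$ is the subgroup of $\mathrm{Out}^0A_\Gamma$ that is trivial on each $\Delta_j$ and on each vertex. It is finitely presented by (A3). We show by induction that every $N/N_j$ is finitely presented.

**Case 1: $\Delta_j=D_i\cup Z$.** Let $G'<\mathrm{Out}^0A_\Gamma$ be the subgroup that is trivial on $\Delta_1,\dots,\Delta_{j-1}$ and on each vertex of $\Delta_j$. The active vertices of $\Delta_j$ belong to earlier classes, so $N_{j-1}\subset G'$.

The inversions and transvections in $G'$ fix $\Delta_j$. The partial conjugations in $G'$ lie in $N_{j-1}$. By (A3), the two groups therefore have the same image in $\mathrm{Out}\,A_{\Delta_j}$. Also by (A3), $G'$ is finitely presented and the kernel of its restriction map is finitely generated. So $N_{j-1}/N_j$ is finitely presented, and hence so is $N/N_j$.

**Case 2: $\Delta_j=\Gamma_{\ge v}$.** We claim that $N_{j-1}/N_j=T(\Pi_v)$. An automorphism of $A_Z\times\Pi_v$ that is trivial on homology fixes the center $A_Z$ and preserves $\Pi_v$. Elements of $N_{j-1}$ are trivial on each $D_i$. So the image lies in $T(\Pi_v)$.

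For the reverse inclusion, extend the generators of $\mathrm{FR}(\Pi_v)$ to $A_\Gamma$. Extend inversions and transvections of vertices of $C$ by the identity. Extend conjugation of $D_i$ by $u\in(C\cup D)-D_i$ by conjugating all of $Y_i$.

An earlier set $\Delta_l$ misses $C$. Being invariant, it lies in the union of $\mathrm{lk}(v)$ and one component of $\Gamma-\mathrm{st}(v)$. Since $u$ commutes with $\mathrm{lk}(v)$, all our extensions are trivial on $\Delta_l$. They fix the homology classes of the vertices outside $C$. So a product of them lies in $N_{j-1}$ whenever its restriction lies in $T(\Pi_v)$. This proves the claim.

If $|C|\ge4$, Theorem B completes the step. Otherwise Lemma 5.4 gives $\Pi_v=A_D*\langle v\rangle$. Then $T(\Pi_v)$ consists of the classes of the automorphisms $v\mapsto u^{-1}vu'$ with $(u,u')\in K(A_D)$. Such an automorphism is inner exactly when $u=u'$ is central in $A_D$. Therefore
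$$N_{j-1}/N_j\cong\prod_UK(A_U).$$
This group is finitely generated, and $N/N_{j-1}$ is finitely presented. So $N/N_j$ has a presentation with finitely many generators, the relations of the groups $K(A_U)$, and finitely many further relations.

Apply Proposition 4.2 to $A_U=A_{U-C_U}*F(C_U)$, obtaining a finite set $S_U$. Every vertex of $U$ dominates $C_U$. So the elements of $S_U$ extend to elements of $\mathrm{IAut}\,A_\Gamma$ that fix all vertices outside $C_U$. Conjugation by these extensions is the diagonal action on $K(A_U)$.

Thus the inclusion $K(A_U)\to N/N_j$ factors through the finitely presented group $K(A_U)\rtimes F(S_U)$. All relations of $K(A_U)$ are therefore consequences of finitely many relations that hold in $N/N_j$. So $N/N_j$ is finitely presented.

Both $N_q$ and $N/N_q$ are finitely presented, and the theorem follows. ∎

## 6. Closing remarks

Theorem A and Corollary 5.3 leave the intermediate finiteness properties undecided. The form of the thickness condition suggests the following.

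**Conjecture 6.1.** For $n\ge2$, the group $\mathrm{IAut}\,A_\Gamma$ has a classifying space with finite $n$-skeleton if and only if, for every triple $(v;x,y)$, there is a vertex $w$ with $v\le w\le x,y$ whose class has at least $n+2$ elements.

Our proof of Proposition 3.3 gives no usable bound on the lengths of the relations.

**Problem 6.2.** Write down a finite presentation of $\mathrm{IAut}\,A_\Gamma$ on Day's generators when every triple is thick, and determine its Dehn function.
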